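# Ozawa's conjecture for prime C\*-algebras, and an exact C\*-algebra that embeds in no nuclear one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ozawa conjectured that there is a nuclear C\*-algebra between any separable exact C\*-algebra and its injective envelope. We prove this for all prime C\*-algebras, in particular all simple ones, and for all C\*-algebras without type I ideals. Separability is necessary: we construct, in ZFC, an exact C\*-algebra that embeds in no nuclear C\*-algebra. We also show that every unital, simple, separable, exact, infinite-dimensional C\*-algebra embeds in $\mathcal O_2$ rigidly and without intermediate C\*-algebras. Finally, all separable simple non-elementary C\*-algebras have the same injective envelope.

## 1. Introduction

Kirchberg proved that every separable exact C\*-algebra embeds in the Cuntz algebra $\mathcal O_2$ [KP]. Ozawa [Oz] asked for a tight version of this theorem, in terms of Hamana's injective envelope $I(A)$ [Ham].

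**Conjecture (Ozawa).** For every separable exact C\*-algebra $A$ there is a nuclear C\*-algebra $N$ with $A\subset N\subset I(A)$.

A unital inclusion of this kind is *rigid*: the identity is the only completely positive map $N\to N$ fixing $A$ pointwise.

### Previous results

Ozawa proved the conjecture for reduced free group algebras. Kalantar and Kennedy [KK] proved it for $C^*_r(\Gamma)$ for all exact discrete groups $\Gamma$. Buss, Echterhoff and Willett [BEW, Corollary 8.4] extended this to $C_0(X)\rtimes_r\Gamma$. Hasegawa [Has] treated certain reduced free products.

Suzuki [Su1] found the first minimal nuclear ambient algebras of non-nuclear C\*-algebras. In [Su2] he considered $D\rtimes_r\mathbb F_\infty$, where $D$ is simple, separable and nuclear and the action has a nonzero fixed point. He embedded it in a Kirchberg algebra rigidly, KK-equivalently, and without intermediate C\*-algebras.

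All these results use a group action or a free product decomposition.

### New results

A C\*-algebra is *antiliminal* if it has no nonzero type I ideal. Every simple C\*-algebra that is not an algebra of compact operators is prime and antiliminal.

**Theorem A.** *Let $A$ be a separable exact C\*-algebra that is prime or antiliminal. Then there is a separable nuclear C\*-algebra $N$ with $A\subset N\subset I(A)$. If $A$ is antiliminal, one can take $N\cong C(Y)\otimes\mathcal O_2$ for a compact metrizable space $Y$. If $A$ is both prime and antiliminal, one can take $N\cong\mathcal O_2$.*

The conjecture is often quoted without separability, for instance in [BEW]. That version is false, and so is the nonseparable version of Kirchberg's theorem. To my knowledge both questions were open.

**Theorem B.** *There is a unital exact C\*-algebra $A$, with $\mathbb K(\ell^2)\subset A\subset\mathbb B(\ell^2)$, that does not embed in any nuclear C\*-algebra. There is also a simple exact C\*-algebra with no such embedding.*

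The method behind Theorem A needs neither exactness nor nuclearity.

**Theorem C.** *Let $A\subset B$ be a unital inclusion of separable C\*-algebras, with $A$ prime and antiliminal and $B$ simple and purely infinite. There is a norm-continuous path of unitaries $(u_t)_{t\ge0}$ in $B$, with $u_0=1$, such that $\iota(a)=\lim_{t\to\infty}u_tau_t^*$ exists for all $a\in A$ and the following hold.*

1. *The inclusion $\iota(A)\subset I(\iota(A))$ extends to an isomorphism $I(B)\cong I(\iota(A))$. In particular, $\iota(A)\subset B$ is rigid.*
2. *If $A$ is simple, no C\*-algebra lies strictly between $\iota(A)$ and $B$.*

**Corollary D.** *Let $A$ be unital, simple, separable, exact and infinite-dimensional. Then $A$ has a unital rigid embedding in $\mathcal O_2$ without intermediate C\*-algebras. If $A$ is KK-equivalent to a separable nuclear C\*-algebra, it also has such an embedding in a Kirchberg algebra that is a KK-equivalence.*

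Thus every non-nuclear $A$ in this class has a minimal nuclear ambient algebra. The hypothesis in the last sentence of the corollary is clearly necessary.

**Corollary E.** *For every separable prime antiliminal C\*-algebra $A$, exact or not, $I(A)\cong I(\mathcal O_2)$.*

I do not settle the separable conjecture in full. Theorem A reduces it to non-prime algebras with an essential type I ideal; see Section 7.

### Method and conventions

Realizing matrix states by excision goes back to Glimm and Kirchberg. Moving states by almost central unitaries is in the spirit of Kishimoto, Ozawa and Sakai [KOS]. Tightening an inclusion by generic choices and inner perturbations is suggested by [Su1, Su2].

The further ingredient is Lemma 3.4. It says that an element outside a subalgebra can be compressed, compatibly with that subalgebra, to any prescribed operator. This gives both Theorem C(2) and Theorem B.

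For nonunital $A$ one has $I(A)=I(\tilde A)$, and unitization preserves our hypotheses. So ambient algebras, inclusions and representations are unital unless stated otherwise. We write ucp for unital completely positive, $A^m$ for the space of columns over $A$, and $B_\omega$ for the norm ultrapower along a free ultrafilter on $\mathbb N$. Standard facts can be found in [BO, Dix].

We use Voiculescu's theorem in the following form [Arv]. Let $C\subset\mathbb B(H)$ and $H$ be separable, and let $\rho$ be a representation of $C$ on a separable space that vanishes on $C\cap\mathbb K(H)$. Then $\mathrm{id}\oplus\rho$ is approximately unitarily equivalent to $\mathrm{id}$, with compact errors.

## 2. Sharp inclusions

Call $A\subset B$ *sharp* if for all $m$, all $b\in M_m(B)_+$ and all $\varepsilon>0$ there is $c\in A^m$ with
$$\big\|(\|b\|-b)c\big\|<\varepsilon\|c\|.$$

For example, this holds if $A$ contains an essential ideal $J$ of $B$. Take $c=g(b)j\neq0$, where $j\in J^m$ and $g$ is a function supported near $\|b\|$.

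**Lemma 2.1.** *If $A\subset B$ is sharp, then $A\subset I(A)$ extends to a \*-isomorphism $I(B)\to I(A)$, and $A\subset B$ is rigid.*

*Proof.* Extend $A\subset I(A)$ to a ucp map $\Phi:I(B)\to I(A)$. It is an $A$-bimodule map. For $b,c$ as above,
$$\big\|(\|b\|-\Phi^{(m)}(b))c\big\|<\varepsilon\|c\|.$$
Hence $\Phi^{(m)}$ preserves the norm of every $b\in M_m(B)_+$. Applying this to $\|x\|\pm x$ shows that it preserves the norms of self-adjoint elements $x$. So $\Phi$ is completely isometric on $B$.

Since $B\subset I(B)$ is an essential extension, $\Phi$ is completely isometric on $I(B)$. Its range is an injective operator system containing $A$, so it equals $I(A)$. A surjective unital complete isometry of C\*-algebras is a \*-isomorphism.

Finally, a ucp map $B\to B$ fixing $A$ extends to $I(B)\cong I(A)$. It is the identity by rigidity of $A\subset I(A)$. ∎

For separable $A$, let $\operatorname{Emb}(A,B)$ be the space of unital embeddings with the point-norm topology. It is complete in the metric $d(\iota,\kappa)=\sum_i2^{-i}\|\iota(a_i)-\kappa(a_i)\|$, where $(a_i)$ is dense in the unit ball of $A$.

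An open set $U\subset\operatorname{Emb}(A,B)$ is *accessible from* $\iota$ if, for every finite $G\subset A$ and every $\delta>0$, there is a skew-adjoint $X\in B$ with
$$\|[X,\iota(a)]\|<\delta\quad(a\in G),\qquad \operatorname{Ad}(\exp X)\circ\iota\in U.$$

**Lemma 2.2.** *Let $U_1,U_2,\dots$ be open sets, each accessible from every unitary conjugate of $\iota_0$. Then there is a continuous unitary path $(u_t)_{t\ge0}$, with $u_0=1$, such that $\operatorname{Ad}u_t\circ\iota_0$ converges to a point of $\bigcap_kU_k$.*

*Proof.* For skew-adjoint $X$ and $0\le s\le1$ we have $\|[\exp(sX),a]\|\le\|[X,a]\|$. Put $r_0=1$. Inductively choose $X_k$ such that $\iota_k=\operatorname{Ad}(\exp X_k)\circ\iota_{k-1}$ lies in $U_k$ and
$$d\big(\operatorname{Ad}(\exp sX_k)\circ\iota_{k-1},\ \iota_{k-1}\big)\le r_{k-1}\qquad(0\le s\le1).$$
Then choose $0<r_k\le r_{k-1}/2$ such that the closed $2r_k$-ball about $\iota_k$ lies in $U_k$.

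Set $u_{k-1+s}=\exp(sX_k)u_{k-1}$. The resulting path of embeddings is Cauchy, and its limit is within $2r_k$ of $\iota_k$ for every $k$. ∎

## 3. Frames

Let $C\subset D$, and let $\rho$ be a representation of $C$ on $K$. A *$\rho$-frame in $D$ of weight $f\in D_+$* is a linear map $T:K\to D$ such that
$$T(\eta)^*T(\xi)=\langle\xi,\eta\rangle f,\qquad aT(\xi)=T(\rho(a)\xi)\quad(a\in C).$$
Two frames $S,T$ are *orthogonal* if $T(\eta)^*S(\xi)=0$ for all $\xi,\eta$.

Call a positive contraction $f\in C$ *flat* if $fe=e$ for some nonzero $e\in C_+$. By functional calculus, $e$ can then be chosen flat too. Also, every positive element of norm one is a limit of flat elements.

If $C$ is simple and purely infinite and $f$ is flat, there is an isometry $s\in C$ with $fs=s$. Indeed, choose $y$ with $y^*e^2y=1$ and put $s=ey$.

**Lemma 3.1.** *Let $C$ be separable, prime and antiliminal. Let $\rho$ be a representation of $C$ on a separable space, and let $\zeta_1,\dots,\zeta_m$ be orthonormal vectors in it. Given a finite set $F\subset C$ and $\varepsilon>0$, there are contractions $t_i\in C$ and a flat $f\in C$ with*
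$$\|t_i^*xt_j-\langle\rho(x)\zeta_j,\zeta_i\rangle f\|<\varepsilon\qquad(x\in F,\ i,j\le m).$$
*If $C$ is simple and purely infinite, one can take $f=1$.*

*Proof.* A separable prime C\*-algebra is primitive. So we may assume that $C\subset\mathbb B(H)$ is irreducible. Since $C$ is antiliminal, it contains no nonzero compact operator. Voiculescu's theorem gives orthonormal vectors $\eta_i\in H$ with
$$|\langle x\eta_j,\eta_i\rangle-\langle\rho(x)\zeta_j,\zeta_i\rangle|<\varepsilon/2\qquad(x\in F).$$

By Kadison's transitivity theorem there are unitaries $v_i\in C$ with $v_i\eta_1=\eta_i$. The vector state of $\eta_1$ is pure. So the excision theorem [AAP] gives $h\in C_+$ of norm one with
$$\|hv_i^*xv_jh-\langle x\eta_j,\eta_i\rangle h^2\|<\varepsilon/2\qquad(x\in F).$$
After a small perturbation, $h$ is flat. Put $t_i=v_ih$ and $f=h^2$.

In the purely infinite case, replace $t_i$ by $t_is$, where $s$ is an isometry with $fs=s$. ∎

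**Lemma 3.2.** *Let $A\subset B$ be as in Theorem C, and let $\sigma$ be a representation of $B$ on a separable space $K$. There are orthogonal frames as follows:*

- *a $\sigma$-frame $S:K\to B_\omega$ of weight $1$;*
- *a $\sigma|_A$-frame $T:K\to A_\omega$ whose weight $f$ is represented by a sequence $(f_n)$ of flat elements of $A$.*

*Proof.* Fix an orthonormal basis $(\zeta_i)$ of $K$. Fix increasing finite sets $G_n\subset A$ and $F_n\subset B$ that contain $1$ and have dense unions.

Fix $n$ and put $L=2n^2$. Apply Lemma 3.1 to $(\sigma|_A)^{\oplus L}$, the vectors $\zeta_i\otimes\delta_l$ with $i\le n$ and $l\le L$, the set $G_n$, and the tolerance $1/(nL)$. We get contractions $t_{il}\in A$ and a flat $f_n$.

The matrix $(t_{il}^*t_{jl'})$ is within $1$ of $f_n\otimes1$, so $\|\sum_{i,l}t_{il}t_{il}^*\|\le2$. Hence, for some $l$, the elements $t_i^{(n)}=t_{il}$ satisfy
$$\sum_{i,j\le n}\big\langle\sigma(t_i^{(n)}t_i^{(n)*})\zeta_j,\zeta_j\big\rangle\le 2n/L=1/n.$$

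Next apply Lemma 3.1, with weight $1$, to $\sigma$, the vectors $\zeta_1,\dots,\zeta_n$, the set $F_n\cup\{t_i^{(n)}t_i^{(n)*}:i\le n\}$, and the tolerance $1/n$. The resulting contractions $s_j^{(n)}\in B$ satisfy $\|t_i^{(n)*}s_j^{(n)}\|^2\le2/n$.

Put $T(\zeta_i)=(t_i^{(n)})_n$ and $S(\zeta_i)=(s_i^{(n)})_n$. These extend linearly and continuously to $K$, and
$$T(\eta)^*aT(\xi)=\langle\sigma(a)\xi,\eta\rangle f,\qquad S(\eta)^*bS(\xi)=\langle\sigma(b)\xi,\eta\rangle1,\qquad T(\eta)^*S(\xi)=0$$
for $a\in A$ and $b\in B$. For $w=aT(\xi)-T(\sigma(a)\xi)$, expanding gives $w^*w=0$. So $T$ is a frame, and the same argument applies to $S$. ∎

The next lemma rotates one frame onto another while almost fixing $A$.

**Lemma 3.3.** *Let $A\subset D$, let $\rho$ be a representation of $A$ on $K$, and let $T$ be a $\rho$-frame in $D$ of weight $f\le1$. Fix a finite-dimensional subspace $E\subset K$, a finite set $G\subset A$, and $\delta>0$. To each $\rho$-frame $R$ of weight $1$ orthogonal to $T$, one can assign a skew-adjoint $X_R\in D$ such that:*

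- (a) *$\|[X_R,a]\|<\delta$ for $a\in G$;*
- (b) *$\exp(X_R)\,T(\xi)e=R(\xi)e$ whenever $\xi\in E$, $e\in D$ and $fe=e$;*
- (c) *if $R-R'$ is a frame of weight $g$, then $\|X_R-X_{R'}\|\le\pi\|g\|^{1/2}$.*

*Proof.* Let $R$ be any $\rho$-frame, of weight $g$. For a finite-rank operator $k$ on $K$, define $RkT^*\in D$ by linear extension of
$$\langle\,\cdot\,,\eta\rangle\xi\ \longmapsto\ R(\xi)T(\eta)^*.$$
For a suitable finite orthonormal family $(\zeta_i)$, this element is the product of the row $(R(\zeta_i))$, the scalar matrix of $k$, and the column $(T(\zeta_i)^*)$. Therefore
$$\|RkT^*\|\le\|g\|^{1/2}\|k\|.\tag{1}$$
The frame identities give $[a,RkT^*]=R[\rho(a),k]T^*$ for $a\in A$.

The finite-rank projections dominating $P_E$ form an approximate unit for $\mathbb K(K)$. Their convex hull contains a quasicentral approximate unit [Arv]. So we can fix a finite-rank $0\le k\le1$ that is the identity on $E$ and satisfies $\|[\rho(a),k]\|<\delta/\pi$ for $a\in G\cup G^*$. Put
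$$W=RkT^*,\qquad X_R=\tfrac\pi2(W-W^*).$$
Then (a) and (c) follow from (1). For $\xi$ and $e$ as in (b), orthogonality gives
$$(W-W^*)T(\xi)e=R(\xi)e,\qquad (W-W^*)R(\xi)e=-T(\xi)e.$$
Summing the exponential series gives (b). ∎

**Lemma 3.4.** *Let $A\subset C$ be separable, and let $x\in C$ be self-adjoint with $\operatorname{dist}(x,A)\ge1$. There are $\mu\in\mathbb R$, a representation $\sigma$ of $C$ on a separable space $K$, a subrepresentation $(\rho,K_0)$ of $\sigma|_A$, and a unit vector $\xi\in K_0$ with the following property.*

*Let $S$ be a $\sigma$-frame of weight $1$ in some $D\supset C$. Then for each self-adjoint contraction $z\in D$ there is a $\rho$-frame $R_z$ in $D$ of weight $1$ such that:*

- (a) *$R_z(\xi)^*(x-\mu)R_z(\xi)=z$;*
- (b) *$R_z$ is orthogonal to every frame orthogonal to $S$;*
- (c) *if $\|z\|,\|z'\|\le\frac12$, then $R_z-R_{z'}$ is a frame whose weight has norm at most $\|z-z'\|^2$.*

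*Proof.* By the Hahn–Banach theorem there is a hermitian functional $\varphi$ of norm one with $\varphi|_A=0$ and $\varphi(x)\ge1$. Since $\varphi(1)=0$, its Jordan decomposition is $\frac12(\psi_+-\psi_-)$ for states $\psi_\pm$, and these agree on $A$. Replacing them by two points of the segment joining them, we arrange that $\psi_\pm(x)=\mu\pm1$ for some $\mu$.

Let $\sigma$ be the direct sum of their GNS representations, on $K=K_+\oplus K_-$, with cyclic vectors $\xi_\pm$. Put $\xi=\xi_+$ and $K_0=\overline{\sigma(A)\xi_+}$. The formula $j\sigma(a)\xi_+=\sigma(a)\xi_-$ defines an $A$-equivariant isometry $j:K_0\to K_-$. Set
$$w_\pm(z)=\Big(\frac{1\pm z}2\Big)^{1/2},\qquad R_z(\eta)=S(\eta)w_+(z)+S(j\eta)w_-(z).$$
This is a $\rho$-frame of weight $w_+^2+w_-^2=1$. The left side of (a) equals $w_+^2-w_-^2=z$, and (b) is clear.

The difference $R_z-R_{z'}$ is a frame of weight $\sum_\pm(w_\pm(z)-w_\pm(z'))^2$. For $\|z\|,\|z'\|\le\frac12$, the binomial series gives $\|w_\pm(z)-w_\pm(z')\|\le\frac12\|z-z'\|$. This proves (c). ∎

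## 4. Ozawa's conjecture

For $b\in M_m(B)_+$ and $\varepsilon>0$, define the open set
$$U(b,\varepsilon)=\big\{\iota\in\operatorname{Emb}(A,B):\ \|(\|b\|-b)\iota(c)\|<\varepsilon\|c\|\text{ for some }c\in A^m\big\}.$$
For separable $B$, let $\mathcal U$ be the countable family of these sets in which $m$ and $1/\varepsilon$ are positive integers and $b$ runs through a countable dense subset of $M_m(B)_+$. Every embedding in $\bigcap\mathcal U$ is sharp.

**Proposition 4.1.** *Let $A\subset B$ be as in Theorem C. Let $b\in M_m(B)_+$, let $G\subset A$ be finite, and let $\varepsilon,\delta>0$. There are a skew-adjoint $X\in B$ and a column $c\in A^m$ of norm one such that*
$$\|[X,a]\|<\delta\quad(a\in G),\qquad \big\|(\|b\|-b)\exp(X)c\big\|<\varepsilon.$$

*Proof.* Apply the GNS construction to a state of $M_m(B)$ taking the value $\|b\|$ at $b$. This gives a representation $\sigma$ of $B$ on a separable space $K$, and a unit vector $(\xi_i)\in K^m$ with $\sum_j\sigma(b_{ij})\xi_j=\|b\|\xi_i$.

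Take $S$, $T$ and $(f_n)$ from Lemma 3.2. Choose flat $e_n\in A$ with $f_ne_n=e_n$, and put $e=(e_n)\in A_\omega$. The column $c=(T(\xi_i)e)_i$ over $A_\omega$ satisfies $c^*c=e^2$, so $\|c\|=1$.

Apply Lemma 3.3 with $E=\operatorname{span}\{\xi_i\}$ and $R=S$. Then $\exp(X_S)c=(S(\xi_i)e)_i$. Since $S$ is a frame for all of $B$,
$$b\exp(X_S)c=\|b\|\exp(X_S)c.$$
Represent $X_S$ by skew-adjoint elements of $B$ and $c$ by norm-one columns over $A$. The required inequalities hold for $\omega$-almost every index. ∎

*Proof of Theorem C(1).* Proposition 4.1, applied to $\iota(A)\subset B$, shows that each $U(b,\varepsilon)$ is accessible from every embedding $\iota$. Apply Lemma 2.2 to $\mathcal U$, and then apply Lemma 2.1. ∎

### Proof of Theorem A

**Case 1: $A$ is prime and antiliminal.** Apply Theorem C(1) to a unital embedding $A\subset\mathcal O_2$, which exists by [KP].

**Case 2: $A$ is antiliminal.** We first construct the space $Y$. Let $\Sigma$ be the set of C\*-seminorms $p$ on $A$ with $p(1)=1$. It is compact and metrizable under pointwise convergence. Define
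$$\nu:\operatorname{Prim}A\to\Sigma,\qquad \nu(P)(a)=\|a+P\|.$$
Let $\Omega$ be the set of $P$ such that $\nu$ is continuous at $P$ and $A/P$ is antiliminal.

*Claim: $\Omega$ is dense in $\operatorname{Prim}A$.* The space $\operatorname{Prim}A$ is a Baire space, and each function $P\mapsto\|a+P\|$ is lower semicontinuous [Dix, §3]. Since $A$ is separable, $\nu$ is continuous at a comeagre set of points.

Suppose that $A/P$ is not antiliminal. Then its image in a faithful irreducible representation contains a rank-one projection. So, for some $a$ in a fixed countable dense subset of $A_+$, the element $c=(a-\frac12)_+$ is mapped to an operator of rank one. Thus $P$ belongs to one of the countably many locally closed sets
$$Z_c=\{P:\ c\notin P\text{ and }cAc\text{ is commutative modulo }P\}.$$

A locally closed set is either nowhere dense or has nonempty interior. If $Z_c$ contained $\operatorname{Prim}J$ for a nonzero ideal $J$, then $\overline{cJc}$ would be a nonzero commutative hereditary subalgebra of $A$. It would generate a type I ideal, which is impossible. So each $Z_c$ is nowhere dense, and the claim follows.

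Let $Y$ be the closure of $\nu(\Omega)$ in $\Sigma$. For $g\in C(Y,A)$, the function $p\mapsto p(g(p))$ is continuous. Let $\mathcal A$ be the quotient of $C(Y,A)$ by the ideal of those $g$ for which this function vanishes. Then $\mathcal A$ is a separable continuous field over $Y$ with fibres $A/\ker p$. It is exact, being a quotient of an exact algebra.

By Kirchberg's theorem in the appendix to [Bl], a separable continuous field over a compact metrizable space $Y$, whose section algebra is exact, embeds $C(Y)$-linearly in $B=C(Y,\mathcal O_2)$. Such an embedding is isometric on fibres. It can be taken unital by [Bl, Corollary 2.4]. We obtain a unital \*-homomorphism $\iota_0:A\to B$ with
$$\|\iota_0(a)(p)\|=p(a)\qquad(a\in A,\ p\in Y).\tag{2}$$
It is injective because $\Omega$ is dense.

By Lemmas 2.1 and 2.2, it remains to show that each $U(b,\varepsilon)$ is accessible from each unitary conjugate $\iota$ of $\iota_0$. Note that $\iota$ also satisfies (2). Fix $G$ and $\delta$.

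Choose $P\in\Omega$ such that $p=\nu(P)$ satisfies $\|b(p)\|>\|b\|-\varepsilon/4$. Apply Proposition 4.1 to $b(p)$ and the inclusion $A/P\cong\iota(A)(p)\subset\mathcal O_2$. We get a skew-adjoint $X_0\in\mathcal O_2$ and $c\in A^m$, with $\|\iota(c)(p)\|=1$, such that the inequalities
$$\|[X_0,\iota(a)(y)]\|<\delta/2\quad(a\in G),\qquad \big\|(\|b\|-b(y))\exp(X_0)\iota(c)(y)\big\|<\varepsilon/2$$
hold at $y=p$. They then hold on an open neighbourhood $W$ of $p$.

Choose $\chi\in C(Y,[0,1])$ supported in $W$ and equal to $1$ on a neighbourhood $W_0$ of $p$. Put $X=\chi X_0\in B$. Then $\|[X,\iota(a)]\|<\delta$ for $a\in G$.

Since $\nu$ is continuous at $P$, there is an ideal $J\not\subset P$ such that $\nu(Q)\in W_0$ for every primitive ideal $Q\not\supset J$. By (2), $\iota(J)$ vanishes on $\nu(\Omega)\setminus W_0$.

The image of $J$ in the prime algebra $A/P$ is an essential ideal. Hence there is a contraction $j\in J$ with $\|\iota(cj)(p)\|>\frac12$. Evaluating on the dense set $\nu(\Omega)$ gives
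$$\big\|(\|b\|-b)\exp(X)\iota(cj)\big\|\le\varepsilon/2<\varepsilon\|cj\|.$$
Thus $\operatorname{Ad}(\exp X)\circ\iota\in U(b,\varepsilon)$, as required.

**Case 3: $A$ is prime and not antiliminal.** Here $\mathbb K(H)\subset A\subset\mathbb B(H)$ for a separable $H$, and $I(A)=\mathbb B(H)$ by Lemma 2.1. We may assume $\dim H=\infty$. We use Kirchberg's existence theorem [Ga, Theorem A]:

> (E) If $A_1$ is separable and exact and $D$ is a Kirchberg algebra, then every element of $KK(A_1,D)$ is the class of an injective, possibly nonunital, \*-homomorphism.

Let $\mathcal Q$ be the Calkin algebra of $H$. Put $A_1=A/\mathbb K(H)$, which is exact, and let $\tau:A_1\to\mathcal Q$ be the inclusion. Exact algebras are locally reflexive and $\mathbb K(H)$ is nuclear, so $\tau$ has a ucp lift by the Effros–Haagerup theorem [EH]. It therefore defines a class
$$[\tau]\in\operatorname{Ext}(A_1)^{-1}=KK^1(A_1,\mathbb C).$$

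Take a unital Kirchberg algebra $D$ that is KK-equivalent to $C_0(\mathbb R)$. Represent a KK-equivalence in $KK^1(D,\mathbb C)$ by an injective \*-homomorphism $\theta:D\to\mathcal Q$. By (E), there is an injective $\phi:A_1\to D$ with $[\theta\phi]=[\tau]$.

Thus $\tau$ and $\theta\phi$ become unitarily equivalent after adding split extensions. Cut down by the images of the unit, and absorb the split summands by Voiculescu's theorem. This gives an isometry $v\in\mathcal Q$ with $vv^*=\theta\phi(1)$ and $\tau=v^*\theta\phi(\cdot)v$.

Now $v^*\theta(D)v\cong\phi(1)D\phi(1)$ is a separable nuclear subalgebra of $\mathcal Q$ containing $A_1$. Its preimage $N\subset\mathbb B(H)$ is separable and nuclear, and it contains $A$. ∎

## 5. Excluding intermediate algebras

Let $A\subset B$ be as in Theorem C, with $A$ simple. An *$A$-contraction* is a map $\Theta:B\to B$ of the form
$$\Theta(z)=\sum_{i=1}^rc_izd_i,\qquad c_i,d_i\in A,\quad \sum_ic_ic_i^*\le1,\quad\sum_id_i^*d_i\le1.$$
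Such a map has norm at most one. The next lemma stores any element of $B$ in a small hereditary subalgebra. The element is recovered by a formula whose Lipschitz bound does not depend on that subalgebra.

**Lemma 5.1.** *Let $e\in A$ be flat. There are an $A$-contraction $\Theta$, an isometry $V\in B$ and a self-adjoint contraction $z_0\in B$ such that, for every $y\in B$, the element $Z=z_0+VyV^*$ satisfies*
$$eZe=Z,\qquad \Theta(Z)^*Z\,\Theta(Z)=y.$$

*Proof.* For flat $g\in A$, the set $A_g=\{a\in A:ga=ag=a\}$ is a nonzero hereditary subalgebra. It has no finite-dimensional irreducible representation. By Glimm's lemma [KR, Proposition 4.10], for every $r$ there is a nonzero \*-homomorphism $C_0((0,1],M_r)\to A_g$. By functional calculus, $A_g$ therefore contains two orthogonal flat elements. For every $r$, it also contains $c_1,\dots,c_r$ with $c_i^*c_j=\delta_{ij}h$ and $h$ flat.

Choose orthogonal flat elements $g_1,g_2\in A_e$. Since $A$ is simple and unital, there are $d_1,\dots,d_r\in A$ with $g_1d_i=d_i$ and $\sum_i d_i^*d_i=1$. Choose $c_1,\dots,c_r$ and $h$ in $A_{g_2}$ as above, and an isometry $s\in B$ with $hs=s$. Put
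$$\Theta(z)=\sum_ic_izd_i,\qquad V=\sum_ic_isd_i,\qquad z_0=sg_1+g_1s^*.$$

Then $V^*V=1$, $g_2V=V$ and $g_2s=s$. It follows that $eZe=Z$, and that
$$g_1s=0,\qquad g_1V=0,\qquad c_ig_1=0,\qquad V^*d_i=0.$$
In particular $(sg_1)^2=0$, so $\|z_0\|\le1$. These relations also give $\Theta(Z)=V$ and $V^*ZV=y$. ∎

Let $x,y\in B$ be self-adjoint, with $\|y\|\le1$. Let $O(x,y)$ be the set of embeddings $\iota$ satisfying at least one of the following conditions:

- $\operatorname{dist}(x,\iota(A))<1$;
- there are $\mu\in\mathbb R$, a contraction $t\in\iota(A)$ and an $\iota(A)$-contraction $\Theta$ such that $Z=8t^*(x-\mu)t$ satisfies
$$\|Z\|<3,\qquad\|\Theta(Z)^*Z\,\Theta(Z)-y\|<\tfrac14.\tag{3}$$

This set is open.

**Proposition 5.2.** *The set $O(x,y)$ is accessible from every embedding.*

*Proof.* Identify $A$ with its image, and fix $G$ and $\delta$. If $\operatorname{dist}(x,A)<1$, take $X=0$. Otherwise take $\mu,\sigma,K_0,\xi$ from Lemma 3.4, with $C=B$. Take $S$, $T$ and $(f_n)$ from Lemma 3.2.

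Choose flat $e_n\in A$ with $f_ne_n=e_n$, and apply Lemma 5.1 to each $e_n$. This gives $e\in A_\omega$, elements $V,z_0\in B_\omega$, and a map $\Theta=(\Theta_n)$ on $B_\omega$. The identities of Lemma 5.1 then hold for all elements of $B_\omega$.

Apply Lemma 3.3 to $T|_{K_0}$, with $E=\mathbb C\xi$. For self-adjoint $z\in B_\omega$ with $\|z\|\le\frac12$, put $u_z=\exp(X_{R_z})$. The exponential is $1$-Lipschitz on skew-adjoint elements. So parts (c) of Lemmas 3.3 and 3.4 give
$$\|u_z-u_{z'}\|\le\pi\|z-z'\|.$$
Hence the map
$$z\longmapsto\tfrac18\big(z_0+Vu_z^*yu_zV^*\big)$$
sends the self-adjoint ball of radius $\frac12$ into itself, with Lipschitz constant at most $\pi/4<1$. Let $z$ be its fixed point. Put
$$u=u_z,\qquad Z=8z,\qquad t=T(\xi)e\in A_\omega.$$

By Lemma 5.1,
$$\|Z\|\le2,\qquad eZe=Z,\qquad\Theta(Z)^*Z\,\Theta(Z)=u^*yu.$$
By Lemma 3.3(b), $ut=R_z(\xi)e$. So Lemma 3.4(a) gives
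$$8t^*(u^*xu-\mu)t=8eze=Z.$$

Represent $X_{R_z}$ by skew-adjoint elements $X_n\in B$, and $t$ by contractions in $A$. Conjugate the last two displays by $u$. For $\omega$-almost every $n$, we obtain $\operatorname{Ad}(\exp X_n)|_A\in O(x,y)$ and $\|[X_n,a]\|<\delta$ for $a\in G$. ∎

*Proof of Theorem C(2).* Let $x$ run through a countable dense subset of $B_{sa}$, and $y$ through a countable dense subset of its unit ball. Apply Lemma 2.2 to these sets $O(x,y)$ together with $\mathcal U$. The resulting embedding $\iota$ satisfies part (1).

Let $\iota(A)\subsetneq C\subset B$. Choose a self-adjoint $x'\in C$ at distance $2$ from $\iota(A)$. Choose $x$ in our dense set with $\|x-x'\|<1/2000$. Then $\operatorname{dist}(x,\iota(A))\ge1$, so for each $y$ in our dense set there are $\mu,t,\Theta$ satisfying (3).

The element $Z'=8t^*(x'-\mu)t$ lies in $C$, and $\|Z-Z'\|\le1/250$. Both $Z$ and $Z'$ have norm at most $4$, so
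$$\|\Theta(Z')^*Z'\Theta(Z')-y\|<\frac14+\frac{3\cdot16}{250}<\frac12.$$
Thus the unit ball of $B_{sa}$ lies within distance $\frac12$ of the closed subspace $C_{sa}$. By Riesz's lemma, $C=B$. ∎

*Proof of Corollary D.* For the first statement, apply Theorem C to a unital embedding $A\subset\mathcal O_2$.

Every separable nuclear C\*-algebra is KK-equivalent to a Kirchberg algebra [Rø, Proposition 8.4.5]. So, under the extra hypothesis, (E) gives an embedding $\phi:A\to D$ in a Kirchberg algebra that is a KK-equivalence. Apply Theorem C to $\phi(A)\subset\phi(1)D\phi(1)$. This corner is full and the new embedding is homotopic to the old one, so it is a KK-equivalence. ∎

*Proof of Corollary E.* Embed $A$ and $\mathcal O_2$ unitally in the Calkin algebra, which is simple and purely infinite. The usual countable closing-off argument gives a separable, simple, purely infinite subalgebra $B$ containing both. By Theorem C(1), $I(A)\cong I(B)\cong I(\mathcal O_2)$. ∎

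## 6. Proof of Theorem B

Let $A_0=C^*_r(\mathbb F_2)$. It is simple, separable and exact, and it is not nuclear. Represent it with infinite multiplicity on a separable Hilbert space $H$. Let $q:\mathbb B(H)\to\mathcal Q$ be the quotient map onto the Calkin algebra, and identify $A_0$ with $q(A_0)$.

Let $u_1,u_2,\dots$ be the generators of the full group algebra $C^*(\mathbb F_\infty)$. We use two facts about them.

- For every sequence of contractions $(y_i)$ in a C\*-algebra, the linear map $u_i\mapsto y_i$ is completely contractive. This follows by unitary dilation.
- The exactness constant of $\operatorname{span}\{u_1,\dots,u_n\}$ is at least $n/(2\sqrt{n-1})$ for $n\ge2$ [Pi].

Subspaces of nuclear C\*-algebras have exactness constant $1$. Consequently:

> (P) Let $\theta:C^*(\mathbb F_\infty)\to\mathcal Q$ be an injective \*-homomorphism, and let $\Phi:N\to\mathcal Q$ be ucp. If $N$ contains a bounded sequence $(y_i)$ with $\Phi(y_i)=\theta(u_i)$, then $N$ is not nuclear.

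We enlarge $A_0$ by a type I ideal, chosen so that every possible nuclear ambient algebra would contain such a sequence.

**Lemma 6.1.** *Let $x\in\mathcal Q\setminus A_0$ be self-adjoint. There is a nonunital C\*-subalgebra $J(x)\subset\mathcal Q$, isomorphic to the compact operators and satisfying $A_0J(x)\subset J(x)$, with the following property. There are real numbers $\lambda,\mu$, contractions $a_i,b_i\in J(x)$, and an injective, possibly nonunital, \*-homomorphism $\theta:C^*(\mathbb F_\infty)\to\mathcal Q$ such that*
$$a_i(\lambda x-\mu)b_i=\theta(u_i)\qquad(i\ge1).$$

*Proof.* Choose $\lambda$ with $\operatorname{dist}(\lambda x,A_0)\ge1$. Apply Lemma 3.4 to $\lambda x$ and $A_0\subset C=C^*(A_0,x)$, obtaining $\mu,\sigma,K,K_0,\xi$.

By Voiculescu's theorem there is an isometry $U:K\otimes H\to H$ such that $cU-U(\sigma(q(c))\otimes1)$ is compact for all $c\in q^{-1}(C)$. Hence
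$$S(\eta)=q\big(h\mapsto U(\eta\otimes h)\big)$$
is a $\sigma$-frame in $\mathcal Q$ of weight $1$.

Identify $H$ with $\ell^2(\mathbb Z)\otimes H_1$, where $C^*(\mathbb F_\infty)$ acts faithfully on $H_1$ with infinite multiplicity. Put
$$z=q\Big(\sum_{i\ge1}\big(e_{i,-i}\otimes u_i+e_{-i,i}\otimes u_i^*\big)\Big),\qquad m_{ij}=q(e_{ij}\otimes1).$$
Then $z$ is a self-adjoint contraction. Let $R_z$ be the frame from Lemma 3.4, and set
$$J(x)=\overline{\operatorname{span}}\{R_z(\eta)m_{ij}R_z(\eta')^*:\ \eta,\eta'\in K_0,\ i,j\in\mathbb Z\}.$$
The frame identities show that $J(x)\cong\mathbb K(K_0\otimes\ell^2(\mathbb Z))$ and that $A_0J(x)\subset J(x)$.

The isometry $r=R_z(\xi)$ satisfies $r^*(\lambda x-\mu)r=z$. Also $m_{0,i}\,z\,m_{-i,0}=q(e_{00}\otimes u_i)$. So we can take
$$a_i=rm_{0,i}r^*,\qquad b_i=rm_{-i,0}r^*,\qquad\theta(g)=r\,q(e_{00}\otimes g)\,r^*.\qquad∎$$

The next lemma is an operator version of the classical almost disjoint family of branches of the binary tree.

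**Lemma 6.2.** *There are isometries $v_\alpha\in\mathcal Q\cap A_0'$, indexed by $\alpha\in\{0,1\}^{\mathbb N}$, with pairwise orthogonal ranges.*

*Proof.* By infinite multiplicity, there are isometries $W_s\in\mathbb B(H)$ commuting with $A_0$, indexed by finite binary words $s$, with pairwise orthogonal ranges.

A quasicentral approximate unit gives positive compact operators $d_n$ such that $\sum_n d_n^2=1$ strongly and $\sum_n\|[a,d_n]\|<\infty$ for all $a$ in a dense subset of $A_0$ [Arv]. The strongly convergent sum
$$V_\alpha=\sum_nW_{\alpha|n}\,d_n$$
is an isometry, and it commutes with $A_0$ modulo compact operators. If $\alpha\ne\beta$, then $V_\alpha^*V_\beta$ is a finite sum of operators $d_n^2$, so it is compact. Put $v_\alpha=q(V_\alpha)$. ∎

**The construction.** The algebra $\mathcal Q$ has cardinality $2^{\aleph_0}$. So we can list all countable subsets of $\mathcal Q_{sa}$ as $E_\alpha$, for $\alpha\in\{0,1\}^{\mathbb N}$.

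If $v_\alpha^*E_\alpha v_\alpha\subset A_0$, put $J_\alpha=0$. Otherwise choose $x_\alpha\in v_\alpha^*E_\alpha v_\alpha\setminus A_0$, and put $J_\alpha=v_\alpha J(x_\alpha)v_\alpha^*$.

The algebras $J_\alpha$ are pairwise orthogonal, and $A_0J_\alpha\subset J_\alpha$. Define
$$\mathcal J=q^{-1}\Big(\bigoplus_\alpha J_\alpha\Big),\qquad A=A_0+\mathcal J\subset\mathbb B(H),$$
where $\bigoplus$ denotes the closed linear span.

**The algebra $A$ is exact.** The ideal $\mathcal J$ is type I, hence nuclear. Since $A_0$ is simple and not type I, $A_0\cap\mathcal J=0$. So $A$ is a split extension of $A_0$ by $\mathcal J$. A split extension of exact C\*-algebras is exact: it stays exact under minimal tensor products, and the $3\times3$ lemma applies.

**The algebra $A$ embeds in no nuclear algebra.** Suppose that $A\subset N$ with $N$ nuclear. Replacing $N$ by $1_AN1_A$, we may assume that the inclusion is unital. Extend $A\subset\mathbb B(H)$ to a ucp map $N\to\mathbb B(H)$, and let $\Psi:N\to\mathcal Q$ be its composition with $q$. Then
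$$\Psi(ayb)=q(a)\Psi(y)q(b)\qquad(a,b\in A,\ y\in N).$$

There is a separable C\*-algebra $N_0$, with $A_0\subset N_0\subset N$, such that the inclusion $A_0\to N_0$ is nuclear. To obtain it, adjoin to $A_0$ the ranges of a sequence of completely positive maps $M_{k}\to N$ that witness nuclearity on $A_0$.

Let $F$ be a countable dense subset of $(N_0)_{sa}$. Choose $\alpha$ with $E_\alpha=\Psi(F)$, and put
$$\Phi=v_\alpha^*\Psi(\cdot)v_\alpha.$$
This ucp map is the identity on $A_0$. If $\Phi(F)\subset A_0$, then $\Phi$ maps $N_0$ into $A_0$. The identity map of $A_0$ would then be nuclear, which is false.

So $x_\alpha$ was defined, and $x_\alpha=\Phi(y)$ for some $y\in F$. Take $\lambda,\mu,a_i,b_i,\theta$ from Lemma 6.1 for $x_\alpha$. Lift $v_\alpha a_iv_\alpha^*$ and $v_\alpha b_iv_\alpha^*$ to contractions $\tilde a_i,\tilde b_i\in A$. The sequence
$$y_i=\tilde a_i(\lambda y-\mu)\tilde b_i\in N$$
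is bounded, and
$$\Phi(y_i)=a_i(\lambda x_\alpha-\mu)b_i=\theta(u_i).$$
This contradicts (P).

**A simple example.** The algebra $A$ has a faithful state, since it acts on a separable Hilbert space. Form its reduced free product with $C^*_r(\mathbb F_2)$, equipped with the canonical trace. This algebra is exact by Dykema's theorem [BO, §4.8]. It is simple by Avitzour's theorem [Avi], applied to the decomposition $(A*C(\mathbb T))*C(\mathbb T)$. It contains $A$, so it embeds in no nuclear C\*-algebra. ∎

## 7. The remaining case

Let $A$ be separable and exact. Let $J$ be its largest type I ideal, and let $L=J^\perp$ be its annihilator. Then $A$ embeds in $A/L\oplus A/L^\perp$ and contains the essential ideal $J\oplus L$ of that algebra. By Lemma 2.1,
$$I(A)=I(A/L)\oplus I(A/L^\perp).$$
The algebra $A/L^\perp$ is antiliminal, so Theorem A applies to it. What remains of Ozawa's conjecture is therefore the case of non-prime algebras with an essential type I ideal.

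That case has a different character. Consider an exact algebra between $\bigoplus M_{k_n}$ and $\prod M_{k_n}$. Its injective envelope is the finite algebra $\prod M_{k_n}$. Applied to the algebras built from quasidiagonal approximations, the conjecture would imply that every separable exact quasidiagonal C\*-algebra embeds in a nuclear quasidiagonal one. This is a weak form of the AF-embedding problem, which is surveyed in [Sch].
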